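\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\title{Projective normality of toric manifolds with mild extremal contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\proof}{Proof. \quad}
\newcommand{\qed}{\hfill q.e.d.}
\newcommand{\G}{\mathop{\rm G}\nolimits}
\newcommand{\Pic}{\mathop{\rm Pic}\nolimits}
\newcommand{\cl}{\mathop{\rm cl}\nolimits}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\one}{{\bf 1}}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
\footnote{\hspace*{1.5em} {\em $2020$ Mathematics Subject Classification\/}.
Primary 14M25; Secondary 14E30, 52B20, 13F65.}

\begin{abstract}
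We give a criterion, in terms of extremal rays, for the surjectivity of multiplication maps on smooth projective toric varieties of any dimension. It proves Oda's normality conjecture whenever the normal bundles of the extremal lines have negative part of degree at least $-2$. For an arbitrary smooth projective toric variety, it gives a power of each ample line bundle which is projectively normal with ideal generated by quadrics and cubics. The exponent depends only on these normal bundles, and not on the dimension.
\end{abstract}

\section{Introduction}\label{intro}

\hspace{.5cm} Let $X$ be a smooth projective toric $d$-fold. Oda \cite{oda} asked whether the multiplication map
$$H^0(X,L)\otimes H^0(X,L')\longrightarrow H^0(X,L+L')$$
is surjective for $L$ ample and $L'$ nef. The special case that every ample $L$ is projectively normal is known as {\em Oda's conjecture}. The question is settled for $d=2$ (Fakhruddin \cite{fakhruddin}) and for towers of projective space bundles (see Curtis-Le-Lowen \cite{cll}). The conjecture was recently proved for $d=3$ (see Curtis-Liu \cite{cl} and, for an overview, Haase-Huang \cite{hh}). The general results need a positivity which grows with $d$. The bundle $kL$ is projectively normal for $k\geq d-1$ (see Bruns-Gubeladze-Trung \cite{bgt}), and so is any $L$ of degree at least $2d(d+1)$ on all toric curves (Gubeladze \cite{gubeladze}, Haase-Hofmann \cite{hofmann}).

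The classifications of Bonavero \cite{bonavero} and Sato \cite{sato} show how strongly a toric manifold is controlled by its extremal primitive relations
$$x_1+\cdots+x_m=a_1y_1+\cdots+a_ny_n.$$
We show that these relations also control the multiplication maps. The main result (Theorem \ref{main}) is a numerical criterion for surjectivity, with one inequality for each extremal ray. In particular, an ample $L$ is projectively normal as soon as its degree on each extremal relation is at least
$$a_1+\cdots+a_n-1.$$
This bound involves neither $d$ nor the dimension $m-1$ of the fibers of the contraction. So, the polytope of $L$ may have unimodular simplices of any dimension as faces. For example, Oda's conjecture holds for $X$ if $a_1+\cdots+a_n\leq 2$ for all extremal relations. Under the same bound on the degrees, the ideal of $X$ is generated in degree at most $4$. It is generated in degree at most $3$ if the bound is raised by one (see Section \ref{equations}). We do not settle Oda's conjecture in general. Section \ref{examples} shows that the bound is exact for the rounding property which underlies these results.

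The proof has two steps. First, we show by an $L^2$ estimate that a Minkowski average of fundamental parallelepipeds of a lattice always contains a lattice point (see Section \ref{covering}). Then, we place such parallelepipeds at the vertices of the polytope. They are allowed to stick out of it, as long as their average sticks out by less than one lattice unit.

Some of the ingredients have appeared before. Payne \cite{payne} combined a covering property with rounding in his work on Frobenius splittings. Crespo-Pelayo-Santos \cite{cps} studied polytopes which contain the parallelepipeds at their vertices. The $L^2$ argument is the classical one of H\"ormander and Bombieri, which Nazarov \cite{nazarov} applied to convex bodies.

\section{Primitive relations and bases of the Picard group}\label{prelim}

\hspace{.5cm} This section fixes the notation. We refer to Cox-Little-Schenck \cite{cls} for toric varieties. Let $X$ be a smooth projective toric variety over $\C$, $\Sigma$ its fan and $\G(\Sigma)$ the set of primitive generators of the rays. We write $D_x$ for the toric prime divisor of $x\in\G(\Sigma)$, and we write $\Pic(X)$ additively.

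A {\em primitive collection} is a minimal subset $P=\{x_1,\ldots,x_m\}$ of $\G(\Sigma)$ which does not generate a cone of $\Sigma$. Its {\em primitive relation}
$$x_1+\cdots+x_m=a_1y_1+\cdots+a_ny_n\qquad(a_1,\ldots,a_n\in\Z_{>0})$$
expresses the sum of its elements in the smallest cone containing that sum. No $y_j$ belongs to $P$. The relation defines a $1$-cycle $r(P)$ such that $(D_x\cdot r(P))$ is $1$ for $x\in P$, is $-a_j$ for $x=y_j$, and is $0$ otherwise. We call $P$ {\em extremal} if $r(P)$ spans an extremal ray of the Mori cone.

\begin{Prop}[Batyrev \cite{batyrev}, Reid \cite{reid}]\label{cone}
The cycles $r(P)$ generate the Mori cone of $X$. In particular, $A\in\Pic(X)_\R$ is nef if and only if $(A\cdot r(P))\geq 0$ for every extremal $P$.
\end{Prop}

We count linearly equivalent divisors only once. Let $\{D_i\}_{i\in I}$ be the set of {\em distinct} classes in $\Pic(X)$ of toric prime divisors.

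\begin{Def}
{\rm
For a primitive collection $P$, we put
$$m(P):=\#\{i\in I\mid (D_i\cdot r(P))=1\}\quad\mbox{and}\quad
\nu(P):=\sum_{i\in I}\max\{0,-(D_i\cdot r(P))\}.$$
We denote by $\nu(X)$ the maximum of $\nu(P)$ over the extremal $P$.
}
\end{Def}

We have $m(P)\leq m$, $\nu(P)\leq a_1+\cdots+a_n$ and
\begin{equation}\label{sum}
\sum_{i\in I}(D_i\cdot r(P))=m(P)-\nu(P).
\end{equation}
If $P$ is extremal, then the nontrivial fibers of its contraction are copies of ${\bf P}^{m-1}$. Their normal bundle is the sum of $\bigoplus_j\mathcal{O}(-a_j)$ and a trivial bundle.

For $u\in\R^I$, put $\cl(u):=\sum_iu_iD_i\in\Pic(X)_\R$. Inequalities and ceilings of vectors are taken coordinatewise, and $\one:=(1,\ldots,1)$. For $L\in\Pic(X)$, we have the polytope
$$\Delta_L:=\{u\in\R^I\mid u\geq 0,\ \cl(u)=L\}.$$
The monomials of degree $L$ in the Cox ring form a basis of $H^0(X,L)$. By adding up the exponents of the variables of the same degree, we attach to each such monomial a point of $\Delta_L\cap\Z^I$, which we call its {\em type}. If a monomial has type $w$, then it has a divisor of type $u$ for every $u\in\Z^I$ with $0\leq u\leq w$. Hence, the multiplication map for $L$ and $L'$ is surjective if and only if
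\begin{equation}\label{split}
\Delta_{L+L'}\cap\Z^I=(\Delta_L\cap\Z^I)+(\Delta_{L'}\cap\Z^I).
\end{equation}

For a maximal cone $\sigma\in\Sigma$, the divisors $D_x$ with $x\notin\sigma$ form a $\Z$-basis of $\Pic(X)$. We call the corresponding subset $B\subset I$ a {\em basis}. We use two standard facts.
\begin{enumerate}
\item[(B1)] For every basis $B$, a nef class has nonnegative coordinates with respect to $\{D_j\}_{j\in B}$.
\item[(B2)] If $L$ is ample, then the support of every point of $\Delta_L$ contains a basis.
\end{enumerate}
The first is the convexity of the support function. The second holds because $\Sigma$ is the normal fan of the usual lattice polytope of $L$, so that the facets through any point of that polytope correspond to the rays of a cone of $\Sigma$.

Let $J\subset I$ be a subset which contains a basis. We regard $\R^J$ as a coordinate subspace of $\R^I$, and put
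$$\Lambda_J:=\{u\in\Z^J\mid\cl(u)=0\}.$$
For a basis $B$ and $i\notin B$, let $e_i^B$ be the element of $\Lambda_{B\cup\{i\}}$ whose $i$-th coordinate is $1$. If $B\subset J$, then $\{e_i^B\}_{i\in J\setminus B}$ is a $\Z$-basis of $\Lambda_J$.

\begin{Lem}\label{optimal}
For every linear function $\xi$ on $\Lambda_J\otimes\R$, there exists a basis $B\subset J$ such that $\xi(e_i^B)\geq 0$ for all $i\in J\setminus B$.
\end{Lem}

\proof
Extend $\xi$ to $\R^J$, and take an ample class $H$. The polytope $\Delta_H\cap\R^J$ is not empty by (B1). Let $v$ be a vertex which minimizes $\xi$. Since $v$ is a vertex, the classes $D_j$ with $v_j>0$ are linearly independent. So, the support of $v$ is a basis $B$ by (B2). For $i\in J\setminus B$ and small $\varepsilon>0$, the point $v+\varepsilon e_i^B$ lies in the polytope. Thus $\xi(e_i^B)\geq 0$.\qed

\begin{Lem}\label{average}
Let $w,\varphi\in\R^J$ with $\varphi\leq w$. For each basis $B\subset J$, let $p_B\in\R^J$ be the point with $\cl(p_B)=\cl(w)$ whose $i$-th coordinate is $\varphi_i$ for all $i\in J\setminus B$. Then, $w$ is a convex combination
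$$w=\sum_{B\subset J}\mu_Bp_B.$$
If $\varphi_i<w_i$ for all $i\in J$, then we can take all the $\mu_B$ positive.
\end{Lem}

\proof
We have $w-p_B=\sum_{i\in J\setminus B}(w_i-\varphi_i)e_i^B$. By Lemma \ref{optimal}, every linear function on $\Lambda_J\otimes\R$ is nonnegative on some $w-p_B$. So, $0$ lies in the convex hull of these vectors. In the case of strict inequalities, every nonzero linear function is positive on some $w-p_B$. Then $0$ is an interior point of the convex hull, and the last assertion follows.\qed

\section{Averages of parallelepipeds}\label{covering}

\hspace{.5cm} The lattice points which we need will be exponents in the Laurent expansion of a holomorphic function on a torus. We construct this function by the following form of H\"ormander's theorem.

\begin{Thm}[Demailly \cite{demailly}]\label{l2}
Let $T$ be a Stein manifold of dimension $n$ with a K\"ahler form $\omega$, not necessarily complete. Let $\psi$ be a plurisubharmonic function with $\sqrt{-1}\partial\bar\partial\psi\geq\omega$. Then, for every $\bar\partial$-closed $(n,1)$-form $g$ with $\int_T|g|_\omega^2e^{-\psi}dV_\omega<\infty$, there exists an $(n,0)$-form $s$ such that $\bar\partial s=g$ and $\int_T|s|_\omega^2e^{-\psi}dV_\omega<\infty$.
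\end{Thm}

A {\em fundamental parallelepiped} of a lattice $\Lambda$ is a real translate of $\sum_{e\in E}[0,1]e$, where $E$ is a $\Z$-basis of $\Lambda$.

\begin{Prop}\label{cover}
Let $C_1,\ldots,C_r$ be fundamental parallelepipeds of $\Lambda$, and let $\mu_1,\ldots,\mu_r$ be nonnegative real numbers with sum $1$. Then, the Minkowski sum $\mu_1C_1+\cdots+\mu_rC_r$ contains a point of $\Lambda$.
\end{Prop}

\proof
We may assume $\Lambda=\Z^n$ with $n\geq 1$. Write the Minkowski sum as $q+Z$, where $q\in\R^n$ and $Z=\sum_k\mu_k\sum_{e\in E_k}[0,1]e$ for bases $E_1,\ldots,E_r$.

Let $T=(\C^*)^n$, with identity element $o$ and Haar measure $d\lambda$. For $t\in T$, put $\xi=(\log|t_1|,\ldots,\log|t_n|)$. Fix $0<\varepsilon<1$, and define
\begin{align*}
\psi(t):={}&2\langle q,\xi\rangle+(1-\varepsilon)\sum_k\mu_k\sum_{e\in E_k}\log|t^e-1|^2\\
&+\varepsilon n\log\|t-o\|^2+\varepsilon\log(1+\|t\|^2).
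\end{align*}
All the terms are plurisubharmonic. So, $\psi$ satisfies the assumption of Theorem \ref{l2} for $\omega=\varepsilon\sqrt{-1}\partial\bar\partial\log(1+\|t\|^2)$. We need three properties of $\psi$.

\bigskip

(1) \underline{$e^{-\psi}$ is locally integrable on $T\setminus\{o\}$.} The characters $t^e$ $(e\in E_k)$ are coordinates on $T$. So, $F_k:=\prod_{e\in E_k}|t^e-1|^{-2(1-\varepsilon)}$ is locally integrable. It remains to note that $\prod_kF_k^{\mu_k}\leq\sum_k\mu_kF_k$.

\bigskip

(2) \underline{$e^{-\psi}$ is not integrable near $o$.} Near $o$, each $|t^e-1|$ is at most a constant multiple of $\|t-o\|$. Since $(1-\varepsilon)n+\varepsilon n=n$, the function $e^{-\psi}$ is at least a positive multiple of $\|t-o\|^{-2n}$ there.

\bigskip

(3) \underline{Growth.} Let $S$ be the convex hull of $0$ and the standard basis of $\R^n$. Put
$$Z_\varepsilon:=q+(1-\varepsilon)Z+\varepsilon(n+1)S\quad\mbox{and}\quad h(\xi):=\max_{z\in Z_\varepsilon}\langle z,\xi\rangle.$$
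Up to additive constants, $\log|t^e-1|^2$ is at most $2\max\{0,\langle e,\xi\rangle\}$, while $\log\|t-o\|^2$ and $\log(1+\|t\|^2)$ are at most $2\max\{0,\xi_1,\ldots,\xi_n\}$. Hence, $\psi-2h(\xi)$ is bounded above.

\bigskip

Let $\Omega=d\log t_1\wedge\cdots\wedge d\log t_n$, and let $\chi$ be a smooth function with compact support which equals $1$ near $o$. The form $g=\bar\partial(\chi\Omega)$ has compact support in $T\setminus\{o\}$. By (1) and Theorem \ref{l2}, there exists a function $\eta$ such that $f:=\chi-\eta$ is holomorphic and
$$\int_T|\eta|^2e^{-\psi}d\lambda<\infty.$$
Near $o$, we have $\eta=1-f$. So, $f(o)=1$ by (2). By (3), $\int_T|f|^2e^{-2h(\xi)}d\lambda$ is finite.

Expand $f=\sum_{u\in\Z^n}c_ut^u$. Parseval's formula on the orbits of the compact torus gives
$$\sum_{u\in\Z^n}|c_u|^2\int_{\R^n}e^{2(\langle u,\xi\rangle-h(\xi))}d\xi<\infty.$$
Take $u$ with $c_u\neq 0$. If $u\notin Z_\varepsilon$, then $\langle u,\xi\rangle>h(\xi)$ on a nonempty open cone, and the integral diverges. Therefore, $Z_\varepsilon$ contains a lattice point for every $\varepsilon$. These sets are uniformly bounded, so the same lattice point occurs for a sequence $\varepsilon\to 0$. It lies in $q+Z$.\qed

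\section{Multiplication maps}\label{multiplication}

\hspace{.5cm} We now state and prove the criterion. We keep the notation of Section \ref{prelim}.

\begin{Def}
{\rm
A nef class $L\in\Pic(X)$ is {\em admissible} if there exists $\theta\in[0,1)^I\cup\{\one\}$ such that
\begin{equation}\label{adm}
\bigl((L+\cl(\theta))\cdot r(P)\bigr)\geq m(P)-1
\end{equation}
for every extremal primitive collection $P$.
}
\end{Def}

By (\ref{sum}), the condition for $\theta=\one$ is
$$(L\cdot r(P))\geq\nu(P)-1.$$

\begin{Thm}\label{main}
Let $X$ be a smooth projective toric variety, $L$ an ample class and $L'$ a nef class. If both are admissible, then
$$H^0(X,L)\otimes H^0(X,L')\longrightarrow H^0(X,L+L')$$
is surjective. In particular, every admissible ample class is projectively normal.
\end{Thm}

Let $L$ and $\theta$ satisfy (\ref{adm}). For a basis $B$, we define the parallelepiped
$$C_B:=\{u\in\R^I\mid\cl(u)=L,\ -\theta_i\leq u_i\leq 1-\theta_i\mbox{ for all }i\notin B\}.$$
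If $B\subset J$, then $C_B\cap\R^J$ is a translate of $\sum_{i\in J\setminus B}[0,1]e_i^B$, since $0\in[-\theta_i,1-\theta_i]$. It lies in the affine space $\{u\in\R^J\mid\cl(u)=L\}$, whose integral points form a coset of $\Lambda_J$. So, by Proposition \ref{cover},
\begin{equation}\label{point}
\Z^J\cap\sum_{B\subset J}\mu_B(C_B\cap\R^J)\neq\emptyset
\end{equation}
for any nonnegative weights $\mu_B$ with sum $1$. The following lemma measures how far $C_B$ sticks out of $\Delta_L$.

\begin{Lem}\label{box}
Let $L$ be a nef class which satisfies $(\ref{adm})$ for $\theta$.
\begin{enumerate}
\item For every basis $B$, we have $u\geq-\theta$ on $C_B$.
\item Suppose that $\theta=\one$ and that $J$ contains a basis. Then, for every $j\in J$, there exists a basis $B\subset J$ such that $u_j\geq 0$ on $C_B\cap\R^J$.
\item Suppose that $\theta=\one$ and that $(L\cdot r(P))\geq\nu(P)$ for every extremal $P$. Then, $u_j\geq 0$ on $C_B$ whenever $j\in B$.
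\end{enumerate}
\end{Lem}

\proof
(1) For $u\in C_B$, consider the class
$$A:=\sum_{j\in B}(u_j+\theta_j)D_j=L+\cl(\theta)-\sum_{i\notin B}(u_i+\theta_i)D_i.$$
Let $P$ be extremal. Since $P$ is not contained in any cone of $\Sigma$, the basis $B$ contains one of the $m(P)$ indices with $(D_i\cdot r(P))=1$. The coefficients of the last sum lie in $[0,1]$. So, this sum has degree at most $m(P)-1$ on $r(P)$. Hence, $A$ is nef by (\ref{adm}) and Proposition \ref{cone}, and (B1) gives $u_j+\theta_j\geq 0$ for $j\in B$.

(2) By Lemma \ref{optimal}, there exists a basis $B\subset J$ such that the $j$-th coordinate of $e_i^B$ is nonpositive for all $i\in J\setminus B$. Let $v\in\R^B$ be the point with $\cl(v)=L$. We have $v\geq 0$ by (B1). Every $u\in C_B\cap\R^J$ is of the form $v+\sum_{i\in J\setminus B}u_ie_i^B$ with $u_i\leq 0$. So, $u_j\geq v_j\geq 0$.

(3) In this case, $((L+\cl(\one))\cdot r(P))\geq m(P)$. With $A$ as in (1), the class $A-D_j$ is obtained from $L+\cl(\one)$ by subtracting a combination of the $D_i$ with coefficients in $[0,1]$. So, it is nef, and (B1) gives $u_j\geq 0$.\qed

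\bigskip

Proof of Theorem \ref{main}. \quad We verify (\ref{split}). Choose $\theta$ for $L$ and $\theta'$ for $L'$, and let $C_B$ and $C'_B$ be the corresponding parallelepipeds. Let $w\in\Delta_{L+L'}\cap\Z^I$, and let $J$ be its support. Since $L+L'$ is ample, $J$ contains a basis.

For a basis $B\subset J$, we can write
$$C_B\cap\R^J=c_B+\Pi_B\quad\mbox{and}\quad C'_B\cap\R^J=c'_B+\Pi_B,$$
where $\Pi_B=\sum_{i\in J\setminus B}[-1/2,1/2]e_i^B$. For $i\in J\setminus B$, the $i$-th coordinate of $c_B+c'_B$ is $\varphi_i:=1-\theta_i-\theta'_i$. We have $\varphi_i\leq 1\leq w_i$ for all $i\in J$. So, Lemma \ref{average} gives a convex combination
$$w=\sum_{B\subset J}\mu_B(c_B+c'_B).$$
If $\theta=\one$ or $\theta'=\one$, then $\varphi_i\leq 0<w_i$, and we take all the $\mu_B$ positive.

By (\ref{point}), there exists an integral point
$$u\in\sum_{B\subset J}\mu_B(c_B+\Pi_B).$$
Since $\Pi_B=-\Pi_B$, the integral point $u':=w-u$ lies in $\sum_B\mu_B(c'_B+\Pi_B)$. We have $\cl(u)=L$ and $\cl(u')=L'$.

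We claim that $u_j>-1$ for all $j\in J$. By (1) in Lemma \ref{box}, we have $u_j\geq-\theta_j$. This proves the claim unless $\theta=\one$. If $\theta=\one$, take $B$ as in (2) in Lemma \ref{box}. Then $u_j\geq-(1-\mu_B)>-1$.

Since $u$ is integral, it follows that $u\geq 0$. The same argument gives $u'\geq 0$. This proves (\ref{split}).

Finally, if $L$ is ample and admissible, then so is $kL$ for every $k\geq 1$, with the same $\theta$. Thus, the section ring of $L$ is generated in degree one.\qed

\bigskip

By taking $\theta=\one$, we obtain the following.

\begin{Cor}\label{normal}
Let $X$ be a smooth projective toric variety of any dimension, and $L$ an ample class.
\begin{enumerate}
\item If $(L\cdot r(P))\geq\nu(P)-1$ for every extremal $P$, then $L$ is projectively normal.
\item $kL$ is projectively normal for every positive integer $k\geq\nu(X)-1$.
\item If $\nu(X)\leq 2$, then the multiplication map is surjective for any two ample classes. In particular, Oda's conjecture holds for $X$.
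\item If $\nu(X)\leq 1$, then the multiplication map is surjective for any ample class and any nef class.
\end{enumerate}
\end{Cor}

\section{Defining equations}\label{equations}

\hspace{.5cm} B\o gvad's conjecture predicts that the ideal of $X$ in the embedding by $|L|$ is generated by quadrics (see \cite{hh}). We prove a bound on the degrees of the generators which does not depend on the dimension.

\begin{Thm}\label{ideal}
Let $L$ be an ample class on a smooth projective toric variety $X$, and $I_L$ the homogeneous ideal of $X$ in the embedding by $|L|$.
\begin{enumerate}
\item If $(L\cdot r(P))\geq\nu(P)-1$ for every extremal $P$, then $I_L$ is generated in degree at most $4$.
\item If $(L\cdot r(P))\geq\nu(P)$ for every extremal $P$, then $I_L$ is generated in degree at most $3$.
\end{enumerate}
In particular, for any ample $L$, the ideal $I_{kL}$ is generated by quadrics and cubics for every positive integer $k\geq\nu(X)$.
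\end{Thm}

The proof rests on the following rounding property, which holds even for points slightly outside $\Delta_L$.

\begin{Prop}\label{round}
Let $a\in\R^I$ with $\cl(a)=L$. Suppose that either
\begin{enumerate}
\item $L$ is as in $(1)$ in Theorem $\ref{ideal}$ and $a_i>-1/2$ for all $i$, or
\item $L$ is as in $(2)$ in Theorem $\ref{ideal}$ and $a_i\geq-1/2$ for all $i$.
\end{enumerate}
Then, there exists $u\in\Delta_L\cap\Z^I$ such that $u_i\leq\max\{0,\lceil 2a_i\rceil\}$ for all $i$.
\end{Prop}

\proof
Take $\theta=\one$, and let $c_B$ be the center of $C_B$. Its coordinates outside $B$ are $-1/2$. Lemma \ref{average} for $J=I$ gives a convex combination $a=\sum_B\mu_Bc_B$. The set $C:=\sum_B\mu_BC_B$ is symmetric about $a$.

In the case (1), we take all the $\mu_B$ positive. By (1) and (2) in Lemma \ref{box}, every coordinate is greater than $-1$ on $C$. By (\ref{point}), there exists an integral point $u\in C$. Since $2a-u\in C$, we have $-1<u_i<2a_i+1$ for all $i$. This gives the assertion.

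In the case (2), let $J$ be the union of the bases $B$ with $\mu_B>0$. By (1) and (3) in Lemma \ref{box}, the coordinates indexed by $J$ are greater than $-1$ on $C$. By (\ref{point}), there exists $u\in C\cap\Z^J$. Then $-1<u_i<2a_i+1$ for $i\in J$, and $u_i=0$ for $i\notin J$.\qed

\bigskip

For $w\in\Delta_{kL}\cap\Z^I$, let $\Gamma(w)$ be the graph whose vertices are the points $u\in\Delta_L\cap\Z^I$ with $u\leq w$. Two vertices $u$ and $u'$, possibly equal, are adjacent if $u+u'\leq w$.

\begin{Lem}\label{connected}
Let $k\geq 5$ in the case $(1)$ of Theorem $\ref{ideal}$, and $k\geq 4$ in the case $(2)$. Then, $\Gamma(w)$ is connected.
\end{Lem}

\proof
First, we show that two vertices $u,u'$ with $u+u'\leq w+\one$ have a common neighbor. The point $a=(w-u-u')/(k-2)$ satisfies $\cl(a)=L$ and $a_i\geq-1/(k-2)$. So, Proposition \ref{round} applies to it. Since $2/(k-2)\leq 1$, we get $u''\in\Delta_L\cap\Z^I$ with
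$$u''_i\leq\max\{0,w_i-u_i-u'_i\}\quad\mbox{for all }i.$$
This point is adjacent to both $u$ and $u'$.

Next, consider the convex set $K:=\{p\in\Delta_{2L}\mid p\leq w\}$. For $p\in K$, put
$$V(p):=\{u\in\Delta_L\cap\Z^I\mid u\leq\lceil p\rceil\}.$$
This is a set of vertices of $\Gamma(w)$. It is not empty, by Proposition \ref{round} for $a=p/2$. The same proposition for $a=(w-p)/(k-2)$ gives a vertex $u'$ with $u'\leq\lceil w-p\rceil$. We have $u+u'\leq w+\one$ for every $u\in V(p)$. By the first step, $V(p)$ lies in a single connected component of $\Gamma(w)$.

If $p'\in K$ is close enough to $p$, then $\lceil p'\rceil\geq\lceil p\rceil$, and hence $V(p')\supset V(p)$. So, this component is locally constant in $p$. Since $K$ is convex, it does not depend on $p$. Finally, every vertex $u$ belongs to $V(p)$ for $p=u+(w-u)/(k-1)\in K$.\qed

\bigskip

Proof of Theorem \ref{ideal}. \quad Let $k$ be as in Lemma \ref{connected}. The degree $k$ part of $I_L$ is spanned by binomials, each given by two factorizations of a monomial $W$ of degree $kL$ in the Cox ring into $k$ monomials of degree $L$. We have to show that these binomials lie in the ideal $I'$ generated by the elements of $I_L$ of degree less than $k$.

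Let $\Gamma(W)$ be the graph on the monomials of degree $L$ which divide $W$, in which $U$ and $U'$ are adjacent if $UU'$ divides $W$. Two factorizations with a common factor are congruent modulo $I'$. By Corollary \ref{normal}, any two adjacent vertices occur together in some factorization. So, it suffices to show that $\Gamma(W)$ is connected.

Let $w$ be the type of $W$. If $U$ has type $u$ and $u+u'\leq w$, then $W/U$ has a divisor of type $u'$. Thus, paths in $\Gamma(w)$ lift to $\Gamma(W)$. By Lemma \ref{connected}, it remains to join two vertices $U$ and $U'$ of the same type.

We can pass from $U$ to $U'$ through divisors of $W$ by exchanging one variable at a time. So, we may assume $U'=Uz'/z$, where $z$ and $z'$ are distinct variables of the same degree. Then $z'$ divides $W/U$. Choose a factorization $W/U=U_2\cdots U_k$ such that $z'$ divides $U_2$. Since $U'$ divides $UU_2$, the vertex $U_3$ is adjacent to both $U$ and $U'$.\qed

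\section{Examples}\label{examples}

\hspace{.5cm} We describe some varieties to which the criterion applies, and one which shows its limit.

\bigskip

(I) \underline{$a_1+\cdots+a_n\leq 2$.} Suppose that the right-hand side of every extremal primitive relation of $X$ is one of the following.
\begin{center}
\begin{tabular}{|c||l|} \hline
$x_1+\cdots+x_m=$ & Contraction \\ \hline\hline
$0$ & projective space bundle \\ \hline
$y$ & smooth blow-down \\ \hline
$2y$ & divisorial, with normal direction $\mathcal{O}(-2)$ \\ \hline
$y_1+y_2$ & small, with normal directions $\mathcal{O}(-1)^{\oplus 2}$ \\ \hline
\end{tabular}
\end{center}
Then, every ample class on $X$ is projectively normal, and its ideal is generated in degree at most $4$. There is no restriction on $m$, on the dimension or on the Picard number.

\bigskip

(II) \underline{Anti-canonical embeddings.} Let $X$ be a toric Fano manifold. We have $(-K_X\cdot r(P))=m-(a_1+\cdots+a_n)$. So, $-K_X$ is projectively normal if
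$$2(a_1+\cdots+a_n)\leq m+1$$
for every extremal primitive relation.

\bigskip

(III) \underline{Divisorial contractions to curves.} The toric Fano $d$-folds listed in Sato \cite[Section 4]{sato} have a relation $x_1+\cdots+x_{d-1}=\alpha x$, where $\alpha$ can be as large as $d-2$. Still, all their ample classes are admissible, and they illustrate the different choices of $\theta$. Note that two toric prime divisors are linearly equivalent exactly when they have the same degree on every $r(P)$. In Case 3 of (IIb) (4) of that list, we can take $\theta=\one$. In Case 3 of (IIIb), we take $\theta_i=1/2$ for the classes of $D_{x_2}$ and $D_{x_3}$, and $\theta_i=0$ otherwise. In all the other cases, we have $m(P)\leq 2$ for every $P$, and we take $\theta=0$.

\bigskip

(IV) \underline{The bound in Proposition \ref{round} is sharp.} Let $\lambda\geq 1$, $\alpha=\lambda+2$ and $n\geq 2\alpha\lambda$. Let $X$ be the ${\bf P}^{n-1}$-bundle over $({\bf P}^1)^n$ with the primitive relations
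$$x_1+\cdots+x_n=0\quad\mbox{and}\quad y_i+z_i=\alpha x_i\quad(1\leq i\leq n).$$
Let $L$ be the ample class of degree $\lambda$ on each of them. Then $(L\cdot r(P))\geq\nu(P)-2$ for every $P$. Write $u_i$ and $v_i$ for the coordinates corresponding to $D_{x_i}$ and $D_{y_i}\sim D_{z_i}$, respectively. The polytope $\Delta_L$ is given by
$$u_i\geq 0,\quad u_1+\cdots+u_n=\lambda\quad\mbox{and}\quad v_i=\lambda+\alpha u_i.$$
At the point with $u_1=\cdots=u_n=\lambda/n$, we have $\lceil 2v_i\rceil=2\lambda+1$ for all $i$. However, every integral point of $\Delta_L$ has some $u_i\geq 1$, and then $v_i\geq 2\lambda+2$. So, $\nu(P)-1$ cannot be replaced by $\nu(P)-2$ in Proposition \ref{round}.

\begin{Rem}
{\rm
The variety in (IV) is a tower of projective space bundles, so it satisfies Oda's conjecture. The example shows only that the general conjecture cannot be proved through the rounding property of Proposition \ref{round}.
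}
\end{Rem}

\begin{thebibliography}{99}

\bibitem{batyrev} V. V. Batyrev, On the classification of smooth projective toric varieties, Tohoku Math. J. 43 (1991), 569--585.

\bibitem{bonavero} L. Bonavero, Toric varieties whose blow-up at a point is Fano, math.AG/0012229.

\bibitem{bgt} W. Bruns, J. Gubeladze and N. V. Trung, Normal polytopes, triangulations, and Koszul algebras, J. Reine Angew. Math. 485 (1997), 123--160.

\bibitem{cls} D. A. Cox, J. B. Little and H. K. Schenck, Toric Varieties, Grad. Stud. Math. 124, Amer. Math. Soc., Providence, RI, 2011.

\bibitem{cps} L. Crespo, \'A. Pelayo and F. Santos, Ewald's conjecture and integer points in algebraic and symplectic toric geometry, arXiv:2310.10366.

\bibitem{cll} J. Curtis, T. Le and C. Lowen, On smooth combinatorial products of simplices, arXiv:2609.25181.

\bibitem{cl} J. Curtis and G. Liu, Integer decomposition property of three-dimensional smooth polytopes: a shorter proof, arXiv:2610.17270.

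\bibitem{demailly} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. (4) 15 (1982), 457--511.

\bibitem{fakhruddin} N. Fakhruddin, Multiplication maps of linear systems on smooth projective toric surfaces, math.AG/0208178.

\bibitem{gubeladze} J. Gubeladze, Convex normality of rational polytopes with long edges, Adv. Math. 230 (2012), 372--389.

\bibitem{hofmann} C. Haase and J. Hofmann, Convex-normal (pairs of) polytopes, Canad. Math. Bull. 60 (2017), 510--521.

\bibitem{hh} C. Haase and K. Huang, Smooth 3-polytopes, arXiv:2612.37894.

\bibitem{nazarov} F. Nazarov, The H\"ormander proof of the Bourgain-Milman theorem, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2050, Springer, Heidelberg, 2012, 335--343.

\bibitem{oda} T. Oda, Problems on Minkowski sums of convex lattice polytopes, arXiv:0812.1418.

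\bibitem{payne} S. Payne, Frobenius splittings of toric varieties, Algebra Number Theory 3 (2009), 107--119.

\bibitem{reid} M. Reid, Decomposition of toric morphisms, in Arithmetic and Geometry, vol. II, Progress in Math. 36, Birkh\"auser, Boston, 1983, 395--418.

\bibitem{sato} H. Sato, Toric Fano varieties with divisorial contractions to curves, Math. Nachr. 261/262 (2003), 163--170.

\end{thebibliography}
\end{document}
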